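\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Gtil}{\widetilde{G}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\alg}[1]{\ensuremath{\mathtt{#1}}}
\newcommand{\algbox}[1]{\par\medskip\noindent
  \fbox{\begin{minipage}{0.97\textwidth}#1\end{minipage}}\par\medskip}

\title{Nearly Instance-Optimal Spectral Sparsification of Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spielman and Teng proved that every weighted graph has a $(1+\epsilon)$-spectral
sparsifier with $\Ot(n/\epsilon^2)$ edges, and that one can be found in
nearly-linear time. The quantity $n/\epsilon^2$ is right for the worst graphs,
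but for others it is too large by a polynomial factor.

We give an algorithm whose output, on every weighted graph, is within a
polylogarithmic factor of the smallest $(1+\epsilon)$-sparsifier of that graph.
It takes time $\Ot(m+\sqrt{mn}/\epsilon)$, which is nearly linear whenever the
input has at least $n/\epsilon^2$ edges. We also prove that a polylogarithmic
factor is unavoidable, unless NP has algorithms running in time
$n^{O(\log\log n)}$.

The algorithm rests on a new decomposition of graphs into overlapping parts.
This decomposition approximates the pseudoinverse of a Laplacian by
$\Psi\Psi^T$, for a non-negative matrix $\Psi$ with few non-zeros in each row.
\end{abstract}

\section{Introduction}

A spectral sparsifier replaces a graph by a sparser one with almost the same
Laplacian quadratic form. For a weighted graph $G=(V,E,w)$ with $n$ vertices and
$m$ edges, this form is
\[
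 x^TL_Gx=\sum_{(u,v)\in E}w_{(u,v)}\,(x(u)-x(v))^2 .
\]
Following Spielman and Teng~\cite{ST}, we call $\Gtil$ a
\emph{$\sigma$-approximation} of $G$ if
$\sigma^{-1}x^TL_{\Gtil}x\le x^TL_Gx\le\sigma x^TL_{\Gtil}x$ for all $x$.
Their main theorem finds, in time $\Ot(m)$, a reweighted subgraph with
$\Ot(n/\epsilon^2)$ edges that is a $(1+\epsilon)$-approximation.
Batson, Spielman and Srivastava~\cite{BSS} reduced the number of edges to
$O(n/\epsilon^2)$, which is optimal for the complete graph.

These theorems do not say how many edges a particular graph needs. For connected
$G$, let $\opt(G,\epsilon)$ be the least number of edges in a reweighted
subgraph that is a $(1+\epsilon)$-approximation of $G$. This number lies between
$n-1$ and $O(\min(n/\epsilon^2,n^2))$. Thus the known bounds come within a factor
$O(\min(\epsilon^{-2},n))$ of it, and we know of no better guarantee in the
literature.

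Our main result, Theorem~\ref{thm:main}, replaces $n/\epsilon^2$ by the optimum
itself. For every connected weighted graph $G$ and every $\epsilon\in(0,1/2)$, we
find a reweighted subgraph that is a $(1+\epsilon)$-approximation and has
\[
 \Ot\big(\opt(G,\epsilon)\big)\ \text{ edges, in time }\
 \Ot\big(m+\sqrt{mn}/\epsilon\big).
\]
Here $\Ot$ hides a fixed power of $\log(n/\epsilon)$, and nothing depends on the
weights. The time is $\Ot(m)$ if $m\ge n/\epsilon^2$. For smaller $m$, the graph
$G$ already meets the bound of~\cite{ST}. Our output is even nearly as sparse as
the best approximation that may use edges absent from $G$.

One would most like to find $O(\opt(G,\epsilon))$ edges.
Theorem~\ref{thm:hard} shows that no polynomial-time algorithm does so unless
$\mathrm{P}=\mathrm{NP}$. It also shows that a factor $\log^{\Omega(1)}n$ must be
lost unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log\log n)})$. Under the
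latter assumption, the best ratio achievable for $\epsilon\ge n^{-O(1)}$ is
therefore $\log^{\Theta(1)}n$. We do not determine the exponent, and the one in
our upper bound is large.

\section{The Bigger Picture}

Most work since~\cite{ST} has concerned the worst case. Spielman and
Srivastava~\cite{SS} obtained $O(n\log n/\epsilon^2)$ edges by sampling according
to effective resistances. Lee and Sun~\cite{LS}, Jambulapati, Reis and
Tian~\cite{JRT}, and Vaughn~\cite{V} obtained $O(n/\epsilon^2)$ edges in time
$\Ot(m/\epsilon^{O(1)})$. Any of these can be run after our algorithm, with
accuracy $\epsilon/3$ in both stages, to meet both size bounds at once.

The closest work in spirit is that of Basu, Kothari, Liu and Meka~\cite{BKLM}.
They bound the size of sparsifiers for a family of positive semi-definite
matrices by a parameter of that family. Their bound carries a factor
$\epsilon^{-2}$, and for graphs this factor is the whole gap that we wish to
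close.

Our main tool is a family of non-negative functions on the vertices, which we
call a \emph{frame}. It does for an arbitrary graph what the multilevel hat
functions of Bramble, Pasciak and Xu~\cite{BPX} do for a mesh, and what
R\"acke's decomposition~\cite{R} does for cuts. Its construction borrows three
ideas. From~\cite{ST} we take the dichotomy between a balanced cut and a large
part that is well connected within the surrounding graph. From Orecchia, Sachdeva
and Vishnoi~\cite{OSV} we take the use of outliers in a spectral embedding to
reduce a trace. From Goranci, R\"acke, Saranurak and Tan~\cite{GRST} we take the
idea of counting the boundary of a part in its volume.

Given a frame, we change the weights in many small random steps, as in the
discrepancy approach of Reis and Rothvoss~\cite{RR}. Suppressing a few directions
of large variance is a device of Bansal, Jiang and Meka~\cite{BJM}. Measuring
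progress by the logarithms of the weights is a device of Jambulapati, Sachdeva,
Sidford, Tian and Zhao~\cite{JSSTZ}.

\section{Outline}

Section~\ref{sec:background} fixes notation, and Section~\ref{sec:examples}
gives two examples. In Section~\ref{sec:reweight} we define frames and show that
a frame suffices for nearly optimal sparsification. In Section~\ref{sec:decomp}
we build a frame from decompositions at different scales, and in
Section~\ref{sec:cuts} we compute those decompositions. These three sections
assume polynomially bounded weights. Section~\ref{sec:weighted} removes the
assumption and proves the main theorem. Section~\ref{sec:hard}, which can be
read on its own, proves the hardness result.

\section{Background and Notation}\label{sec:background}

Edge weights are positive, and we count arithmetic operations on real numbers.
We orient the edges arbitrarily and write $\nabla_ex=x(u)-x(v)$ for $e=(u,v)$.
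The \emph{energy} of $x$ is $\En(x)=x^TL_Gx$. For $X\subseteq V$, we let $L_X$ and
$\En_X$ be the Laplacian and the energy of the induced subgraph $G(X)$. For a
non-negative function $\mu$ on vertices, we write $\mu(S)=\sum_{v\in S}\mu(v)$ and
$\norm{f}_\mu^2=\sum_v\mu(v)f(v)^2$.

A graph $H$ on $V$ is \emph{$\alpha$-close} to $G$ if
\[
 |x^T(L_H-L_G)x|\le\alpha\,\En(x)\quad\text{for all }x .
\]
A $(1+\alpha)$-approximation is $\alpha$-close. For $\alpha\le1$, an
$(\alpha/2)$-close graph is a $(1+\alpha)$-approximation.

A connected graph, possibly with parallel edges, is \emph{$\Lambda$-bounded} if
it has at most $\Lambda$ vertices, at most $\Lambda$ edges, and weights in
$[1,\Lambda^4]$. Cauchy--Schwarz along a path then gives
\begin{equation}\label{eq:path}
 (x(u)-x(v))^2\le\Lambda\,\En(x)\quad\text{for all }u,v .
\end{equation}
In Sections~\ref{sec:reweight}--\ref{sec:cuts}, $G$ is $\Lambda$-bounded,
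$\Lambda$ exceeds a large constant, and $h=\lceil\log_2\Lambda\rceil$. There, $\Ot$
hides powers of $h$. ``With high probability'' means with probability at least
$1-\Lambda^{-c}$, for a constant $c$ that we may take as large as we like.

Besides standard tail bounds for Gaussian and chi-squared variables, our
algorithm relies on two results.

\begin{theorem}[Kyng and Sachdeva~\cite{KS}]\label{thm:solver}
Let $L$ be the Laplacian of a $\Lambda$-bounded graph with $m$ edges. With high
probability, one can construct in time $\Ot(m)$ a symmetric linear operator $Z$
with $L^+/2\preccurlyeq Z\preccurlyeq2L^+$ that can be applied in time $\Ot(m)$.
\end{theorem}

By adding a ground vertex and using iterative refinement, one can therefore
solve systems in $L$ plus a diagonal matrix with entries in
$[\Lambda^{-O(1)},\Lambda^{O(1)}]$, to any accuracy $\Lambda^{-O(1)}$, in time
$\Ot(m)$.

\begin{theorem}[Gaussian series, see~\cite{T}]\label{thm:gauss}
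If $Y$ is a linear combination of fixed symmetric $q\times q$ matrices with
independent standard Gaussian coefficients, then
$\Pr[\norm{Y}\ge t]\le2q\exp\big(-t^2/(2\norm{\mathbf{E}\,Y^2})\big)$.
\end{theorem}

\section{A few examples}\label{sec:examples}

\subsection{Example 1: The complete graph}

Let $H$ be a $(1+\epsilon)$-approximation of the complete graph $G$, so that
$\norm{L_H-L_G}\le\epsilon n$. Every vertex has weighted degree $\Omega(n)$ in $H$.
If it has only $d\le n/4$ neighbors in $H$, then its row of $L_H-L_G$ has squared
norm $\Omega(n^2/d)$. Hence $d=\Omega(\min(n,\epsilon^{-2}))$. This argument looks
only at the Euclidean norms of rows. We will see that, in the right coordinates,
these norms explain the size of sparsifiers of every graph.

\subsection{Example 2: Joined stars}

Take two stars, each with $k$ edges of weight $1$. Join every leaf $u$ of the
first to every leaf $v$ of the second, with any weight between $\epsilon/(16k)$
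and $\epsilon/(8k)$. Each of these edges has effective resistance at least $1/2$,
so the sampling of~\cite{SS} keeps $\Omega(\min(k/\epsilon,k^2))$ of them.

By cancelling cycles, we can instead replace the bipartite graph by a forest with
the same weighted degrees. Let $\nu$ be the change in the weights, and let $a_u$
and $b_v$ be the values of $x$ at the leaves minus its values at their centers.
As $\nu$ has zero row and column sums, the energy changes by
$-2\sum\nu_{uv}a_ub_v$. This is at most $(\epsilon/4)\En(x)$ in absolute value. So
$O(k)$ edges suffice. Here a few linear functions of the weights had to be
preserved, and all the others could change freely. Our algorithm finds such
functions in general.

\section{Reweighting Graphs}\label{sec:reweight}

An \emph{$s$-frame} for $G$ is a list of functions $\psi_1,\dots,\psi_q$ on $V$,
which we view as the columns of a matrix $\Psi$, such that
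\begin{itemize}
\item[(F.1)] the $\psi_i$ are non-negative, and each vertex lies in at most $s$
  of their supports;
\item[(F.2)] $\En(\psi_i)=1$ for all $i$; and
\item[(F.3)] every $x$ is a constant plus $\Psi c$, for some $c$ with
  $\norm{c}^2\le s\,\En(x)$.
\end{itemize}
Note that $q\le sn$. On each edge at most $2s$ of the $\nabla_e\psi_i$ are
non-zero, so $\En(\Psi c)\le2s\norm{c}^2$ for all $c$. Together with (F.3), this
says that $\Psi\Psi^T$ and $L_G^+$ agree within a factor $2s$ as quadratic forms
on the vectors orthogonal to the constants. It also gives, for every difference
$\Delta$ of two Laplacians,
\begin{equation}\label{eq:frame}
 \frac{1}{2s}\norm{\Psi^T\Delta\Psi}\ \le\
 \max_{\En(x)=1}|x^T\Delta x|\ \le\ s\norm{\Psi^T\Delta\Psi}.
\end{equation}

\begin{theorem}[\alg{Reweight}]\label{thm:reweight}
Let $\Psi$ be an $s$-frame for $G$ with $s=\Ot(1)$, let $F\subseteq E$, and let
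$\epsilon\in[1/\Lambda,1/2]$. The algorithm \alg{Reweight} changes only the
weights of edges in $F$. With high probability it runs in time
$\Ot(m+\sqrt{mn}/\epsilon)$, and
\begin{itemize}
\item[(R.1)] the total weight of $F$ does not increase;
\item[(R.2)] the resulting graph is $\epsilon$-close to $G$; and
\item[(R.3)] if some graph $H$ with $N$ edges is $\alpha$-close to $G$, where
  $\alpha\ge\epsilon$, then at most $\Ot((n+N)\alpha^2/\epsilon^2)$ edges of $F$
  survive.
\end{itemize}
\end{theorem}

For odd $t$, let $p_t$ be the polynomial of degree $(t-1)/2$ with
$p_t(\sin^2\theta)=\sin(t\theta)/(t\sin\theta)$. It can be evaluated by the
Chebyshev recurrence, and it satisfies
\begin{equation}\label{eq:poly}
 p_t(0)=1,\qquad |p_t(z)|\le1,\qquad z\,p_t(z)^2\le t^{-2}
 \qquad\text{for }z\in[0,1].
\end{equation}
Below, $w$ denotes the current weights and $L_w$ their Laplacian, while $\En$
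always refers to the input. The constant $c_2$ is large, and $c_1$ is large in
terms of $c_2$.

\algbox{$\alg{Reweight}(G,F,\Psi,\epsilon)$\\[2pt]
Set $\delta=\epsilon/(c_1s^{3/2}h^3)$ and repeat the following round.
\begin{enumerate}
\item If $|F|\le c_1h^2$, stop. Let $F'$ be the $\lceil|F|/2\rceil$ edges of $F$
  with the smallest values of $\tau_e=w_e\sum_i(\nabla_e\psi_i)^2$. Define
  $b_{ij}\in\R^{F'}$ by $b_{ij}(e)=w_e\nabla_e\psi_i\nabla_e\psi_j$.
\item For each $i$, mark as few pairs $(i,j)$ as possible so that the unmarked
  ones satisfy $\sum_j\norm{b_{ij}}^2\le\delta^2$. Call $(i,j)$ \emph{protected}
  if $(i,j)$ or $(j,i)$ is marked. If more than $|F|/4$ pairs are protected,
  stop.
\item Let $B$ have the columns $b_{ij}/\norm{b_{ij}}$, for the protected pairs.
  Let $t$ be the least odd integer with $t^2\ge32s^2q/(\delta^2|F|)$, and let
  $P=p_t(BB^T/4s^2)$. Compute $y=P\xi$ for a standard Gaussian vector $\xi$.
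\item For $e\in F'$, multiply $w_e$ by $1\pm y_e/(c_2\sqrt h)$. Use one sign for
  all edges, chosen so that the total weight does not increase.
\item Delete from $F$ and from the graph all edges of $F$ of weight below
  $\Lambda^{-4}$.
\end{enumerate}}

The algorithm never sees $H$. The next lemma is the only place where $H$ enters,
and it is where we need the frame to be non-negative.

\begin{lemma}[Few protected pairs]\label{lem:few}
Suppose that the current graph is $\epsilon$-close to $G$, and let $H$ be as in
(R.3). Then at most $2s^2(n+2N)(1+64s^2\alpha^2/\delta^2)$ pairs are protected.
\end{lemma}
\begin{proof}
Let $S$ be the set of pairs $(i,j)$ for which the supports of $\psi_i$ and
$\psi_j$ intersect or are joined by an edge of $H$. Then
$q\le|S|\le s^2(n+2N)$. Let $S_i=\{j:(i,j)\in S\}$ and
$A=\Psi^T(L_H-L_w)\Psi$. By \eqref{eq:frame}, $\norm{A}\le4s\alpha$.

If $(i,j)\notin S$, then for every pair of vertices $e=(u,v)$,
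\[
 \nabla_e\psi_i\nabla_e\psi_j=-\psi_i(u)\psi_j(v)-\psi_i(v)\psi_j(u)\le0 ,
\]
and this expression vanishes on the edges of $H$. Thus there is no cancellation
in $A_{ij}$:
\[
 A_{ij}=\sum_ew_e|\nabla_e\psi_i\nabla_e\psi_j|\ge\norm{b_{ij}}.
\]
Put $\rho_i=\sum_{j\notin S_i}A_{ij}$. Every row of $A$ has Euclidean norm at most
$\norm A$, so $\rho_i\le|(A\mathbf 1)_i|+\sqrt{|S_i|}\norm A$. Therefore
\[
 \sum_i\rho_i^2\le2(q+|S|)\norm A^2\le64s^2\alpha^2|S| .
\]
In row $i$, consider marking $S_i$ together with the at most $\rho_i^2/\delta^2$
other entries that exceed $\delta^2/\rho_i$. The squares of the remaining entries
sum to at most $\delta^2$. Step 2 marks no more pairs than this, and the lemma
follows by summing over $i$.
\end{proof}

\begin{lemma}[One round]\label{lem:round}
Suppose that $L_w\preccurlyeq2L_G$ and that the round reaches step 3. With high
probability, step 4 changes each weight by at most half its value, changes the
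energy of every $x$ by $O(s^{3/2}\delta)\En(x)$, and decreases
$\sum_{e\in F}\ln w_e$ by $\Omega(|F|/h)$. The implied constants do not depend on
$c_1$.
\end{lemma}
\begin{proof}
By (F.2), $\sum_{e\in F}\tau_e\le2q$. So $\tau_e\le4q/|F|$ on $F'$, and for every
$i$
\begin{equation}\label{eq:row}
 \sum_j\norm{b_{ij}}^2=\sum_{e\in F'}w_e(\nabla_e\psi_i)^2\tau_e\le8q/|F| .
\end{equation}
The matrix $B$ has unit columns and at most $4s^2$ non-zeros in each row, so
$\norm B^2\le4s^2$. By \eqref{eq:poly}, $\norm P\le1$ and
$\norm{PB}^2\le4s^2/t^2$.

Let $\Delta$ be the Laplacian with weights $w_ey_e$ on $F'$, and let
$Y=\Psi^T\Delta\Psi$. Then $Y_{ij}=\langle Pb_{ij},\xi\rangle$. For a unit vector
$z$ we have $\mathbf E\norm{Yz}^2=\sum_j\|P\sum_iz_ib_{ij}\|^2$. We split the inner
sum into its protected and unprotected terms. By \eqref{eq:row} and the choice
of $t$,
\[
 \sum_j\Big\|P\sum_{i:\,(i,j)\text{ protected}}z_ib_{ij}\Big\|^2
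 \le\frac{4s^2}{t^2}\sum_{i,j}z_i^2\norm{b_{ij}}^2\le\delta^2 .
\]
For fixed $j$, each edge lies in the supports of at most $2s$ vectors $b_{ij}$. So
\[
 \sum_j\Big\|P\sum_{i:\,(i,j)\text{ unprotected}}z_ib_{ij}\Big\|^2
 \le2s\sum_{(i,j)\text{ unprotected}}z_i^2\norm{b_{ij}}^2\le2s\delta^2 .
\]
Hence $\norm{\mathbf E\,Y^2}\le6s\delta^2$, and Theorem~\ref{thm:gauss} gives
$\norm Y=O(\delta\sqrt{sh})$ with high probability. The claim about energies
follows from \eqref{eq:frame}.

Since $\norm P\le1$, with high probability $\norm y_\infty\le c_2\sqrt h/2$ and
$|\sum_ey_e|\le c_2\sqrt{h|F|}$. The matrix $P$ is the identity on the kernel of
$B^T$, which has dimension at least $|F|/4$. So $\norm y^2\ge|F|/8$ with high
probability. We have $\ln(1+z)\le z-z^2/4$ for $|z|\le1/2$. For either sign, the
sum of logarithms therefore changes by at most $\sqrt{|F|}-|F|/(32c_2^2h)$. This
is at most $-|F|/(64c_2^2h)$, because $|F|>c_1h^2$.
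\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reweight}]
Property (R.1) is enforced by step 4, and it keeps all weights at most
$\Lambda^5$. Let $\Phi=\sum_{e\in F}\ln(2\Lambda^4w_e)$. At the start of a round
each term lies between $\ln2$ and $O(h)$. After step 4 each term is non-negative,
so step 5 cannot increase $\Phi$. As long as Lemma~\ref{lem:round} applies, each
round thus multiplies $\Phi$ by at most $1-\Omega(h^{-2})$. There are then
$O(h^3)$ rounds.

By the choice of $\delta$, step 4 changes the energy of $x$ by at most
$(\epsilon/2)\En(x)$ over all these rounds. By \eqref{eq:path}, all deletions
together change it by at most $\Lambda^{-2}\En(x)$. By induction, the graph stays
$\epsilon$-close to $G$ and Lemma~\ref{lem:round} applies in every round. This
proves (R.2). Property (R.3) follows from the stopping rules and
Lemma~\ref{lem:few}.

The vectors $b_{ij}$ have $O(s^2|F|)$ non-zeros in all, and step 2 is done by
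sorting. So a round takes time $\Ot(m+t|F|)=\Ot(m+\sqrt{n|F|}/\epsilon)$.
\end{proof}

\section{Graph Decompositions}\label{sec:decomp}

It remains to find a frame.

\begin{theorem}[Frames]\label{thm:frame}
With high probability, one can compute an $\Ot(1)$-frame for a $\Lambda$-bounded
graph in time $\Ot(m)$.
\end{theorem}

Cutting a graph along edges creates jumps, and jumps have high energy. We
therefore let our parts overlap and fade into one another. For $\gamma>0$, write
$\En^\gamma(f)=\En(f)+\gamma\norm f^2$. A \emph{decomposition at scale $\gamma$}
is a family of non-negative functions $\varphi_I$ that sum to $1$ and satisfy
\begin{itemize}
\item[(D.1)] each vertex lies in $\Ot(1)$ of their supports;
\item[(D.2)] $\sum_I\En(\varphi_If)\le\Ot(1)\,\En^\gamma(f)$ for every $f$; and
\item[(D.3)] for every $x$ there are numbers $a_I$ with
  $\sum_I\En^\gamma\big(\varphi_I(x-a_I)\big)\le\Ot(1)\,\En(x)$.
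\end{itemize}
Products of functions are pointwise. Property (D.2) says that the parts fade
slowly, and (D.3) says that they are well connected.

\begin{theorem}[\alg{Decompose}]\label{thm:decomp}
For every $\gamma\in[\Lambda^{-2},\Lambda^5]$, one can compute a decomposition at
scale $\gamma$ in time $\Ot(m)$, with high probability.
\end{theorem}

Before proving this, we show how it yields a frame.

\begin{proof}[Proof of Theorem~\ref{thm:frame}]
Let $\gamma_j=2^{-j}\Lambda^5$, and let $k=O(h)$ be the first index with
$\gamma_k\le\Lambda^{-2}$. At scale $\gamma_0$ use the indicators of single
vertices. They satisfy (D.2) because weighted degrees are at most $\gamma_0$, and
(D.3) with $a_v=x(v)$. At scale $\gamma_k$ use the single function $1$, which
satisfies (D.3) by \eqref{eq:path}. At the other scales use
Theorem~\ref{thm:decomp}.

The frame consists of the non-constant products $\varphi_I\varphi_J$ of functions
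from consecutive scales, each normalized to have energy $1$. Properties (F.1) and
(F.2), and the running time, follow from (D.1).

For (F.3), fix $x$, take the numbers $a_I$ from (D.3), and put
$f_I=\varphi_I(x-a_I)$. Let $x_j=\sum_Ia_I\varphi_I$, summed over scale
$\gamma_j$. Then $x_0=x$, and $x_k$ is constant. With $I$ ranging over scale
$\gamma_j$ and $J$ over scale $\gamma_{j+1}$,
\[
 x_j-x_{j+1}=\sum_{I,J}(a_I-a_J)\varphi_I\varphi_J
 \qquad\text{and}\qquad
 (a_I-a_J)\varphi_I\varphi_J=\varphi_If_J-\varphi_Jf_I .
\]
The first identity expands $x$ in the frame, up to a constant. By the second, the
squares of the coefficients at step $j$ sum to at most
\[
 2\sum_{I,J}\big(\En(\varphi_If_J)+\En(\varphi_Jf_I)\big)
 \le\Ot(1)\Big(\sum_J\En^{\gamma_j}(f_J)+\sum_I\En^{\gamma_{j+1}}(f_I)\Big)
 \le\Ot(1)\,\En(x).
\]
Here we used (D.2), and then (D.3) with $\gamma_j=2\gamma_{j+1}$. Summing over $j$
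proves (F.3).
\end{proof}

\section{Soft Cuts}\label{sec:cuts}

We prove Theorem~\ref{thm:decomp} by splitting the graph recursively. In the
first two subsections, $G(X)$ is connected, $\mu$ is a function on $X$ with values
in $[\Lambda^{-O(1)},\Lambda^{O(1)}]$, and $M$ is the diagonal matrix of $\mu$.

\subsection{Finding a cut or a core}

\begin{lemma}[\alg{CutOrCore}]\label{lem:core}
There is a $\beta=h^{-O(1)}$ in $(0,1)$ with the following property. Given
$T\ge1$, one can find with high probability, in time nearly linear in the size of
$G(X)$, either
\begin{itemize}
\item[(a)] a function $g:X\to[0,1]$ with $\En_X(g)=O(h\mu(X)/T)$, such that
  $\{g=0\}$ and $\{g=1\}$ both have measure at least $\beta\mu(X)$; or
\item[(b)] a set $C\subseteq X$ with $\mu(C)\ge0.9\mu(X)$, such that for all $x$
  \[ \min_a\sum_{v\in C}\mu(v)(x(v)-a)^2\le4T\En_X(x). \]
\end{itemize}
\end{lemma}
\begin{proof}
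Take $Z$ from Theorem~\ref{thm:solver} for $L_X$. We start with $C=X$ and shrink
$C$ in rounds. Let $\Pi$ be the orthogonal projection onto the vectors supported
on $C$ and orthogonal to $\sqrt\mu$, and let $A=\Pi M^{1/2}ZM^{1/2}\Pi$. The left
side of the inequality in (b) equals $\|\Pi M^{1/2}x\|^2$, which is at most
$2\norm A\En_X(x)$.

In each round, draw a matrix $R$ with $k=\Theta(h)$ columns and independent
$N(0,1/k)$ entries, and compute $Y=A^hR$. With high probability, the squared norm
of each row $v$ of $Y$ is within a factor $2$ of $(A^{2h})_{vv}$, and
$\Tr R^TA^{2h-1}R\le2\Tr A^{2h-1}$. If $\norm Y_F^2\le T^{2h}$, then
$\norm A\le2T$, and we return $C$.

Otherwise $\Tr A^{2h}\ge T^{2h}/2$. Let $y:X\to\R^k$ be given by the rows of
$ZM^{1/2}\Pi A^{h-1}R$, translated to have $\mu$-mean zero on $C$. For $v\in C$,
the vector $\sqrt{\mu(v)}\,y(v)$ is row $v$ of $Y$. As $ZL_XZ\preccurlyeq2Z$, the
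energies of the coordinates of $y$ sum to at most
\[
 4\Tr A^{2h-1}\le4|X|^{1/2h}(\Tr A^{2h})^{1-1/2h}=O(\norm Y_F^2/T).
\]
Rescale $y$ so that $\sum_{v\in C}\mu(v)\norm{y(v)}^2=\mu(C)$. Its total energy is
then $O(\mu(X)/T)$. Call $v\in C$ an \emph{outlier} if $\norm{y(v)}^2>10r$, where
$r=\Theta(h^2)$ is fixed below. The outliers have measure at most
$\mu(X)/(10r)$.

If the outliers contribute at least half of $\sum_C\mu\norm y^2$, we remove them
from $C$ and begin another round. They account for at least $1/8$ of the diagonal
of $A^{2h}$. The new matrix is $\Pi'A\Pi'$, for a projection $\Pi'$ onto vectors
that vanish on the outliers. By Jensen's inequality,
\[
 \Tr(\Pi'A\Pi')^{2h}\le\Tr\Pi'A^{2h}\Pi'\le(7/8)\Tr A^{2h}.
\]
The trace starts at most $\Lambda^{O(h)}$ and is at least $1/2$ as long as we
continue. So there are at most $r=\Theta(h^2)$ rounds, and
$\mu(C)\ge0.9\mu(X)$ throughout.

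If the outliers contribute less than half, then some coordinate $y_j$ has
$\sum\mu y_j^2\ge\mu(C)/(2k)$ over the other vertices of $C$. Put
$t=1/(4\sqrt k)$. The vertices with $|y_j|<2t$ contribute at most $\mu(C)/(4k)$ to
this sum. After negating $y_j$ if necessary, $\{y_j\ge2t\}$ therefore has measure
at least $\mu(C)/(80kr)$. On $C$, the function $y_j$ has mean zero and variance at
most $1$. By Cantelli's inequality, $\{y_j\le t\}$ has measure at least
$\mu(C)/(17k)$. We return $g=y_j/t-1$, truncated to $[0,1]$. It satisfies (a) with
$\beta=1/(100kr)$.
\end{proof}

\subsection{Smoothing the cut}

In case (b) of Lemma~\ref{lem:core}, let $g$ be the indicator of $X-C$. In both
cases put $\mu'=(1-g)\mu$. Given $\lambda=h^{-O(1)}\le1$ and a positive integer
$K=\Ot(1)$, we split $X$ as follows.

\algbox{$\alg{Split}(X,\mu)$
\begin{enumerate}
\item Obtain $g$ from Lemma~\ref{lem:core} with $T=c_3h/(\beta\lambda)$, for a
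  large constant $c_3$.
\item Let $u$ solve $(L_X+\lambda M)u=\lambda Mg$. Compute $\hat u$ with
  $\norm{\hat u-u}_\infty\le\Lambda^{-c_4}$, for a large constant $c_4$.
\item Choose $j$ uniformly from $\{0,\dots,K-1\}$. Let $\theta$ be
  $3K\hat u-K-j$, truncated to $[0,1]$.
\item Set $X_+=\{\theta>0\}$ and $X_-=\{\theta<1\}$. Set
  $\nu(v)=\sum_ew_e(\nabla_e\theta)^2$, summed over the edges of $G(X)$ at $v$.
\end{enumerate}}

A given vertex lies in both $X_+$ and $X_-$ for at most one value of $j$. The
purpose of step 2 is the following discrete form of Caccioppoli's inequality. It
ties the new boundary measure $\nu$ to the old measure.

\begin{lemma}[\alg{Split}]\label{lem:split}
For every function $f$ on $X$,
\begin{itemize}
\item[(S.1)] $\norm f_\nu^2\le O(K^2)\big(\En_X(f)+\lambda\norm f_{\mu'}^2\big)$, and
\item[(S.2)] $\sum_{v\in X_-}\mu(v)f(v)^2\le16\big(\En_X(f)/\lambda+\norm f_{\mu'}^2\big)$.
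\end{itemize}
Moreover,
\begin{itemize}
\item[(S.3)] $\mu(X_+)\le(1-\beta/2)\mu(X)$, and in case (a) the same holds for
  $X_-$.
\end{itemize}
\end{lemma}
\begin{proof}
By the maximum principle, $z=1-u$ takes values in $[0,1]$. It satisfies
$L_Xz+\lambda Mz=\lambda\mu'$. For an edge $e=(a,b)$,
\[
 \nabla_ez\,\nabla_e(f^2z)=(\nabla_e(fz))^2-z(a)z(b)(\nabla_ef)^2 .
\]
Taking the inner product of the equation for $z$ with $f^2z$ therefore gives
\begin{equation}\label{eq:cacc}
 \En_X(fz)+\lambda\norm{fz}_\mu^2\le\En_X(f)+\lambda\norm f_{\mu'}^2 .
\end{equation}
As $z\ge1/4$ on $X_-$, this proves (S.2).

From $f(a)\nabla_ez=\nabla_e(fz)-z(b)\nabla_ef$, and the same identity with $a$
and $b$ exchanged, we get
\[
 \sum_{e=(a,b)}w_e\,(f(a)^2+f(b)^2)(\nabla_ez)^2\le4\En_X(fz)+4\En_X(f).
\]
We have $|\nabla_e\theta|\le3K(|\nabla_ez|+2\Lambda^{-c_4})$. So \eqref{eq:cacc}
gives (S.1), up to an extra term $O(K^2\Lambda^{5-2c_4})\norm f^2$. Since
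$\mu'(X)\ge\Lambda^{-O(1)}$, inequality \eqref{eq:path} for $G(X)$ gives
$\norm f^2\le\Lambda^{O(1)}(\En_X(f)+\lambda\norm f_{\mu'}^2)$. This absorbs the
extra term when $c_4$ is large.

For (S.3), note that $u\ge1/4$ on $X_+$ and $u\le3/4$ on $X_-$. In case (b),
$\sum\mu u=\sum\mu g\le0.1\mu(X)$, so $\mu(X_+)\le0.4\mu(X)$. In case (a), we use
that $u$ minimizes $\En_X(u)+\lambda\norm{u-g}_\mu^2$. Thus
$\norm{u-g}_\mu^2\le\En_X(g)/\lambda\le\beta\mu(X)/32$, and $|u-g|<1/4$ outside a
set of measure $\beta\mu(X)/2$. So $X_+$ misses a part of $\{g=0\}$ of measure at
least $\beta\mu(X)/2$, and $X_-$ misses such a part of $\{g=1\}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:decomp}}

We call the following procedure with $X=V$, $\mu\equiv\gamma$ and $\varphi\equiv1$.
Its parameters are chosen in the order $D=\Theta(h/\beta)$, $K=6D$,
$s_0=\Theta(h)$ and $\lambda=1/(c_5K^2s_0D)$, with large constants.

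\algbox{$\alg{Decompose}(X,\mu,\varphi)$
\begin{enumerate}
\item Run $\alg{Split}(X,\mu)$ to obtain $\theta$, $\nu$, $X_+$ and $X_-$.
\item For each component $Y$ of $G(X_+)$, recurse on $Y$ with the restrictions of
  $\mu+\nu$ and $\varphi\theta$.
\item In case (a), do the same for each component of $G(X_-)$, with
  $\varphi(1-\theta)$. In case (b), output $\varphi(1-\theta)$, extended by zero
  to $V$.
\end{enumerate}}

We name a call by its set $X$, and write $\mu_X$ and $\nu_X$ for its measures.

\paragraph{Depth.}
Taking $f=1$ in (S.1) gives $\nu_X(X)\le O(K^2\lambda)\mu_X(X)\le\beta\mu_X(X)/4$.
By (S.3), the total measure of a child is at most $1-\beta/4$ times that of its
parent. The total starts at most $\Lambda^6$, and every vertex has measure at
least $\Lambda^{-2}$. So each chain of calls has length at most $D$. In
particular the recursion ends, and the outputs sum to $1$.

\paragraph{Overlap.}
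Fix a vertex $v$, and say that a call \emph{duplicates} $v$ if
$v\in X_+\cap X_-$. Given the past, this has probability at most $1/K$. Up to the
$s_0$-th duplication, the calls containing $v$ lie on at most $s_0$ chains, so
there are at most $s_0D$ of them. The probability of $s_0$ duplications is thus
at most $\binom{s_0D}{s_0}K^{-s_0}\le2^{-s_0}$. With high probability, every vertex
lies in at most $s_0$ outputs and at most $s_0D$ calls. This proves (D.1) and the
bound on the running time.

\paragraph{The energy of an output.}
Let $\varphi_I$ be output by the call $X$, and let $a\in X_-$. The value
$\varphi_I(a)$ is a product of factors $\theta(a)$ or $1-\theta(a)$, one from each
call on the chain leading to $X$. Consider an edge $e=(a,b)$. If $b$ leaves the
chain at some call, then that call's factor vanishes at $b$, because children are
connected components. It follows that $|\nabla_e\varphi_I|$ is at most the sum of
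$|\nabla_e\theta|$ over the calls on the chain that contain both $a$ and $b$. The
measures $\nu$ of the calls on the chain add up to $\mu_X+\nu_X-\gamma$ at $a$. By
Cauchy--Schwarz,
\[
 \sum_{e\ni a}w_e(\nabla_e\varphi_I)^2\le D\,(\mu_X(a)+\nu_X(a)-\gamma).
\]
Now $\nabla_e(\varphi_If)=f(a)\nabla_e\varphi_I+\varphi_I(b)\nabla_ef$, and the last
term vanishes unless $b\in X$. Hence, for every $f$,
\begin{equation}\label{eq:out}
 \En^\gamma(\varphi_If)\le2\En_X(f)+2D\sum_{a\in X_-}(\mu_X(a)+\nu_X(a))f(a)^2 .
\end{equation}

\paragraph{Proof of (D.3).}
The call $X$ is in case (b), so $\mu'$ is the restriction of $\mu_X$ to $C$. Let
$a_I$ be the $\mu'$-mean of $x$, and let $f=x-a_I$. By Lemma~\ref{lem:core},
$\norm f_{\mu'}^2\le4T\En_X(x)$. By (S.1) and (S.2), the right side of
\eqref{eq:out} is then $\Ot(1)\En_X(x)$. Each call has at most one output, and each
edge lies in at most $s_0D$ calls. Summing over $I$ proves (D.3).

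\paragraph{Proof of (D.2).}
Let $\bar\nu$ be the sum of $\nu_X$ over all calls, so that
$\mu_X\le\gamma+\bar\nu$. Summing (S.1) over all calls gives
\[
 \norm f_{\bar\nu}^2\le O(K^2s_0D)
 \big(\En(f)+\lambda\gamma\norm f^2+\lambda\norm f_{\bar\nu}^2\big).
\]
By the choice of $\lambda$, the last term contributes at most half of the left
side. So $\norm f_{\bar\nu}^2\le\Ot(1)\En^\gamma(f)$. Summing \eqref{eq:out} over $I$
now proves (D.2). \qed

\section{Sparsifying Weighted Graphs}\label{sec:weighted}

As in~\cite{BK} and~\cite{ST}, we handle arbitrary weights by contracting much
heavier edges. The additional task here is to divide an unknown optimal
sparsifier among the resulting problems. From now on $G$ is any connected simple
weighted graph, and $\Ot$ hides powers of $\log(n/\epsilon)$.

\begin{theorem}[\alg{Sparsify}]\label{thm:main}
Let $G$ be a connected weighted graph with $n$ vertices and $m$ edges, and let
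$\epsilon\in(0,1/2)$. With probability at least $1-1/n$, the algorithm
\alg{Sparsify} runs in time $\Ot(m+\sqrt{mn}/\epsilon)$ and returns a reweighted
subgraph $\Gtil$ such that
\begin{itemize}
\item[(X.1)] $\Gtil$ is a $(1+\epsilon)$-approximation of $G$;
\item[(X.2)] $\Gtil$ has $\Ot(\opt(G,\epsilon))$ edges; and
\item[(X.3)] more generally, if $\alpha\in[\epsilon,1]$ and some graph $H$ on $V$
  with $N$ edges is $\alpha$-close to $G$, then $\Gtil$ has
  $\Ot((n+N)\alpha^2/\epsilon^2)$ edges.
\end{itemize}
\end{theorem}

Taking $\alpha=1$ and the empty graph for $H$ recovers the bound
$\Ot(n/\epsilon^2)$ of~\cite{ST}.

\algbox{$\Gtil=\alg{Sparsify}(G,\epsilon)$
\begin{enumerate}
\item Set $\Lambda=\lceil n/\epsilon\rceil^{20}$. Let $E_i$ be the set of edges with
  weight in $[\Lambda^i,\Lambda^{i+1})$, and let $E_{\ge i}=\bigcup_{j\ge i}E_j$.
\item For each $i$ with $E_i\neq\emptyset$:
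 \begin{enumerate}
 \item Take the edges $E_{i-1}\cup E_i\cup E_{i+1}$, contract the components of
   $E_{\ge i+2}$, and discard loops and isolated vertices. Let $F_i$ be what
   remains of $E_i$. If $F_i=\emptyset$, skip this $i$.
 \item Join a new vertex $o$ to all remaining vertices by edges of weight
   $\Lambda^{i-1/2}$. Call the result $G_i$. After scaling, it is
   $\Lambda$-bounded.
 \item Compute a frame $\Psi_i$ for $G_i$, and run
   $\alg{Reweight}(G_i,F_i,\Psi_i,\epsilon/16)$.
 \end{enumerate}
\item Return the surviving edges of all the $F_i$, with their new weights and
  original endpoints.
\end{enumerate}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The number of vertices of $G_i-o$ is at most twice the difference between the
numbers of components of $E_{\ge i+2}$ and $E_{\ge i-1}$. So the graphs $G_i$ have
$O(n)$ vertices and $O(m)$ edges in all, and they can be formed by sorting and
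union-find. We assume that Theorems~\ref{thm:frame} and~\ref{thm:reweight}
succeed for all of them. The running time follows by Cauchy--Schwarz.

We first prove (X.3), which implies (X.2) because $\opt(G,\epsilon)\ge n-1$. Let
$H_i$ consist of the star at $o$ and the images of those edges of $H$ whose ends
are connected in $E_{\ge i-1}$ but not in $E_{\ge i+2}$. Each edge of $H$ is used
for at most three values of $i$. By (R.3), it suffices to show that $H_i$ is
$\alpha$-close to $G_i$.

Let $x$ be a function on $G_i$ with $x(o)=0$. Lift it to $V$, using the value $0$
on discarded vertices. The edges of $G$ lighter than $\Lambda^{i-1}$ have total
weight at most $n^2\Lambda^{i-1}$. The edges of $H$ between different components
of $E_{\ge i-1}$ have total weight at most $2n^2\Lambda^{i-1}$, as one sees by
applying closeness to the indicators of these components. All other edges of $G$
and $H$ either appear in $G_i$ and $H_i$ or have $\nabla_ex=0$. Therefore
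\[
 |x^T(L_{H_i}-L_{G_i})x|\le\alpha\,x^TL_{G_i-o}\,x+O(n^2\Lambda^{i-1})\norm x^2 ,
\]
where the norm is over the vertices of $G_i$. The last term is at most $\alpha$
times the energy $\Lambda^{i-1/2}\norm x^2$ of the star, as required.

To prove (X.1), fix $x$ on $V$ with $\En(x)=1$. Each edge $(u,v)$ spans the real
interval between $x(u)$ and $x(v)$. Let $U_i$ be the set of real numbers spanned
by some edge of $E_i$ and by no edge of $E_{\ge i+2}$. Let $x_i(v)$ be the length
of $U_i\cap(-\infty,x(v)]$. This function is constant on the contracted sets, and
we extend it by $x_i(o)=0$. On every edge of $G$, $|\nabla_ex_i|\le|\nabla_ex|$.

Let $\En_i$ be the part of $\En(x)$ that comes from $E_i$. Then
$0\le x_i\le n\sqrt{\En_i/\Lambda^i}$, so the energy of $x_i$ on the star is at most
$\En_i$. It follows that $\sum_ix_i^TL_{G_i}x_i\le4$.

Define a vector $d$ on $E$ by $d_e=\nabla_ex_i$ for $e\in E_i$. It vanishes on the
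discarded loops. Let $\tilde w$ be the weights of $\Gtil$. By (R.2),
\[
 \big|\norm d_{\tilde w}^2-\norm d_w^2\big|\le4\cdot\epsilon/16 .
\]
The edges of $E_{\ge i+2}$ span a total length of at most $n\Lambda^{-(i+2)/2}$. So
this number bounds $|d_e-\nabla_ex|$ for $e\in E_i$. By (R.1), $E_i$ has total
weight at most $n^2\Lambda^{i+1}$ under both $w$ and $\tilde w$. There are at most
$n^2$ non-empty classes, so $d$ is within $n^3/\sqrt\Lambda$ of $\nabla x$ in both
weighted norms. Hence
$|x^TL_{\Gtil}x-1|\le\epsilon/4+O(n^3/\sqrt\Lambda)\le\epsilon/2$.
\end{proof}

\section{The Hardness of Doing Better}\label{sec:hard}

\begin{theorem}[Hardness]\label{thm:hard}
It is NP-hard to approximate $\opt(G,\epsilon)$ within any constant factor. For
some $c>0$, no polynomial-time algorithm approximates it within $\log^cn$ unless
$\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log\log n)})$. Both statements hold when
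$\epsilon$ and all weights lie between $n^{-O(1)}$ and $n^{O(1)}$.
\end{theorem}

Like Arora, Babai, Stern and Sweedyk~\cite{ABSS}, we turn a label cover instance
into a search for a sparse solution of linear equations. We then impose the
equations by attaching copies of the instance to a torus at many scales. A
violated equation is seen by the same slowly varying function at all scales, so
its effect accumulates. Every other error is seen mainly at one scale.

\subsection{The gadget}

It is NP-hard to distinguish 3-colorable 5-regular graphs from those in which
every 3-coloring fails on a constant fraction of the edges~\cite{FHKS}. Apply
Raz's parallel repetition theorem~\cite{Raz} to the game in which one player
colors both ends of an edge and the other colors one of its ends. For a constant
$\gamma>0$ and every $t\ge1$, this converts a formula of size $n_0$, in time
$n_0^{O(t)}$, into the following instance, where $K=6^t$.

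There are variables of two kinds, with label sets $[6^t]$ and $[3^t]$
respectively. There are $M$ constraints, and each variable $u$ is in $d_u$ of
them, where $1\le d_u\le K$. A constraint $e$ joins a variable $u$ of the first
kind to a variable $u'$ of the second. It asks that a given $2^t$-to-one map
$\pi_{e,u}$ send the label of $u$ to the label of $u'$. If the formula is
satisfiable, then all constraints can be met. If not, then at most $K^{-\gamma}M$
can be met.

By taking disjoint copies, we assume that $M\ge K^3$. We let $\pi_{e,u'}$ be the
identity. By K\H{o}nig's theorem, we can give the constraints colors
$\chi(e)\in[K]$ so that those at each variable have different colors.

The gadget has a vertex for each variable, a \emph{hub} $o$, and three types of
\emph{terminals}: $v_{u,a}$ for each variable $u$ and each of its labels $a$;
$v_{e,b}$ for each constraint $e$ and $b\in[3^t]$; and $v_{a,j}$ for $a\in[K]$ and
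$j\in[K^2]$. Each terminal has a position $z(v)\in\{0,\pm1\}^D$. The $D\le3K^3$
coordinates are named $0$, $(a,j)$ and $\langle\chi,b\rangle$. Writing $\mathbf e$
for unit vectors, we set
\[
 z(v_{a,j})=\mathbf e_{(a,j)},\qquad
 z(v_{e,b})=\mathbf e_{\langle\chi(e),b\rangle},\qquad
 z(v_{u,a})=\mathbf e_0-\sum_{j\le Kd_u}\mathbf e_{(a,j)}
   \mp\sum_{e\ni u}\mathbf e_{\langle\chi(e),\pi_{e,u}(a)\rangle}.
\]
The sign is minus for variables of the first kind and plus for the second. All
positions have norm at most $2K$.

Suppose that each variable $u$ is given a distribution $\rho_u$ on its labels, and
let $\rho_{e,u}$ be its image under $\pi_{e,u}$. Join $u$ to $v_{u,a}$, and to
$v_{a,j}$ for all $j\le Kd_u$, with weight $\rho_u(a)$. For $e\ni u$, join $u$ to
$v_{e,b}$ with weight $\rho_{e,u}(b)$ if $u$ is of the first kind, and
$1-\rho_{e,u}(b)$ otherwise. The weighted degree of $u$ is at most $3K^2$. Neither
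this degree nor the \emph{moment}
\[
 \sum_vw(u,v)z(v)
\]
depends on $\rho_u$. The weights $w$ of the gadget are those given by the uniform
distributions, under which each $v_{e,b}$ has weighted degree $1$. Finally, we
join $o$ with weight $2M$ to all terminals of the other two types.

\begin{lemma}\label{lem:gadget}
Let $\kappa=1/(12K^2)$.
\begin{itemize}
\item[(G.1)] If the formula is satisfiable, then some reweighting of the gadget
  with $O(KM)$ non-zero weights preserves all weighted degrees and the moments of
  all variables.
\item[(G.2)] If not, consider a reweighting that changes the weighted degree of
  each terminal by at most $\kappa$, and the moments of all but $M/(2K)$ variables
  by at most $\kappa$ in norm. It has at least $K^{1+\gamma/2}M/8$ non-zero
  weights.
\end{itemize}
\end{lemma}
\begin{proof}
For (G.1), let the $\rho_u$ be the point masses of a satisfying labeling. This
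preserves the degree of each $v_{e,b}$. Adjust the edges at $o$ to restore the
degrees of the other terminals. Their weights stay non-negative, since there are
at most $2M$ variables. The degree of $o$ is preserved because all other degrees
are and the gadget is bipartite.

For (G.2), call a variable \emph{good} if its moment changes by at most $\kappa$.
At least $M/2$ constraints join two good variables. Let $\rho_u(a)$ now denote the
new weight of $(u,v_{u,a})$, define $\rho_{e,u}$ as before, and let
$A_u=\{a:\rho_u(a)>\kappa\}$. If $u$ is good, the coordinates $(a,j)$ of its
moment show that it keeps at least $Kd_u|A_u|$ edges.

Let $e$ join good variables $u$ and $u'$. By coordinate $0$, some $b$ has
$\rho_{u'}(b)\ge1/(2K)$. Coordinate $\langle\chi(e),b\rangle$ of both moments,
together with the degree of $v_{e,b}$, gives
$\rho_{e,u}(b)\ge\rho_{u'}(b)-3\kappa\ge1/(4K)$. So $b\in A_{u'}$, and some
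$a\in A_u$ is mapped to $b$.

Let $RM$ be the sum of $|A_u|+|A_{u'}|$ over these constraints. At least $M/4$ of
them have $|A_u|+|A_{u'}|\le4R$. Choosing labels at random from the sets $A_u$
thus meets at least $M/(64R^2)$ constraints in expectation. Hence
$R\ge K^{\gamma/2}/8$, and at least $KRM$ edges are kept.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hard}}

Let $C_0$ be a large integer constant, and let $C_1$ be large in terms of $C_0$.
Put $r=C_1K^{14}$ and $\ell=12D2^r$. Let $\mathbb T$ be the torus graph
$(\mathbb Z/\ell\mathbb Z)^D$ with unit weights. The graph $G$ contains
$\mathbb T$ and one copy of the gadget for each $i\in[r]$ and $p\in\mathbb T$. Let
$Q=r|\mathbb T|$ be the number of copies, let $n$ be the number of vertices of
$G$, and put
\[
 \tau=n^{-40},\qquad\epsilon=C_0\tau K^3\lceil\sqrt M\rceil .
\]
In copy $(i,p)$, we multiply the weights of the gadget by $\tau2^{-i}$ and add
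the following edges:
\begin{itemize}
\item an edge of weight $n^{-30}$ from $o$ to $p$;
\item an edge of weight $1$ from $o$ to each variable; and
\item an edge of weight $n^{10}$ from each terminal $v$ to the point
  $p+2^iz(v)$.
\end{itemize}
These edges and the torus form the \emph{backbone}, whose energy we denote by
$\En_0$. The backbone is connected and has $O(KMQ)$ edges. Its effective
resistances are at most $2n^{30}$, and the gadget edges have total weight at most
$n^3\tau$. So $\En_0\le\En\le2\En_0$.

\paragraph{Satisfiable formulas.}
Keep the backbone, and use the reweighting of (G.1) in every copy. Let $\nu$ be
the change in the unscaled weights. Since degrees are preserved, the energy of
$x$ changes by
\[
 -2\tau\sum_{i,p}\sum_u\big(x(u)-x(o)\big)\cdot2^{-i}\sum_v\nu(u,v)x(v),
\]
where $u$ ranges over the variables of copy $(i,p)$ and $v$ over its terminals.
By Cauchy--Schwarz, this is at most $2\tau\sqrt{\En_0(x)W}$ in absolute value,
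where
\[
 W=\sum_{i,p,u}4^{-i}\Big(\sum_v\nu(u,v)x(v)\Big)^2 .
\]
We have $\sum_v|\nu(u,v)|\le6K^2$. Replacing each $x(v)$ by $x(p+2^iz(v))$ changes
$\sqrt W$ by at most $\sqrt{\En_0(x)}$, because of the edges of weight $n^{10}$.
The resulting form is invariant under translations of $\mathbb T$. Since degrees
and moments are preserved, both $\sum_v\nu(u,v)$ and $\sum_v\nu(u,v)z(v)$ vanish.
By Taylor's theorem, the eigenvalue of the form at frequency
$\xi\in[-\pi,\pi]^D$ is
\[
 \sum_{u,i}4^{-i}\Big|\sum_v\nu(u,v)e^{\sqrt{-1}\,2^i\xi\cdot z(v)}\Big|^2
 \le72K^4M\sum_i4^{-i}\min\big(1,(2^{i+1}K\norm\xi)^4\big)
 =O(K^6M\norm\xi^2).
\]
The last bound sums two geometric series, so it does not grow with $r$. The
Laplacian of $\mathbb T$ has eigenvalue $\Omega(\norm\xi^2)$ at $\xi$. Hence
$W=O(K^6M)\En_0(x)$, and for large $C_0$ the new graph is $(\epsilon/2)$-close to
$G$. Thus $\opt(G,\epsilon)=O(KMQ)$.

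\paragraph{Unsatisfiable formulas.}
Let $H$ be a reweighted subgraph that is a $(1+\epsilon)$-approximation of $G$.
For all $x$ and $x'$,
\begin{equation}\label{eq:bilinear}
 |x^T(L_H-L_G)x'|\le2\epsilon\sqrt{\En_0(x)\En_0(x')}.
\end{equation}
We use only pairs $x,x'$ such that no backbone edge has both $\nabla_ex\ne0$ and
$\nabla_ex'\ne0$. The weights that $H$ gives the backbone then play no role.

First let $x$ indicate the hub and the variables of one copy, and let $x'$
indicate a terminal of that copy. By \eqref{eq:bilinear}, the unscaled weighted
degree of the terminal within the gadget changes by at most
$2^{r+1}(\epsilon/\tau)n^{-10}\le\kappa$.

Next, fix a coordinate $j$. For $p\in\mathbb T$, let $x'(p)$ be the distance from
$p_j$ to $0$ on the cycle of length $\ell$. Extend $x'$ so that it is constant
along all other backbone edges. Then $\En_0(x')=|\mathbb T|$. Call $p$
\emph{regular} if all its coordinates are at distance at least $2^r$ from both $0$
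and $\ell/2$. At least half of all points are regular. In a copy $(i,p)$ with $p$
regular, $x'(u)-x'(v)=\pm2^iz(v)_j$ for all variables $u$ and terminals $v$, with a
sign depending only on $p$.

Let $\Delta_{i,p,u}\in\R^D$ be the change in the unscaled moment of $u$ in copy
$(i,p)$. Let $x$ be supported on the variables of the copies with $p$ regular, so
that $\En_0(x)=\norm x^2$. The left side of \eqref{eq:bilinear} is
$\tau|\sum\pm x(u)(\Delta_{i,p,u})_j|$. Maximizing over $x$ and then summing over
$j$, we obtain
\[
 \sum_i\ \sum_{p\text{ regular}}\ \sum_u\norm{\Delta_{i,p,u}}^2
 \le4D(\epsilon/\tau)^2|\mathbb T| .
\]
The sum ranges over at least $Q/2$ copies. So at least $Q/4$ copies have
\[
 \sum_u\norm{\Delta_{i,p,u}}^2\le16D(\epsilon/\tau)^2/r
 =O(C_0^2K^9M/r)\le\kappa^2M/(2K).
\]
Each of these copies satisfies the hypothesis of (G.2). Thus
$\opt(G,\epsilon)\ge K^{1+\gamma/2}MQ/32$.

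\paragraph{Parameters.}
The two cases differ by a factor $\Omega(K^{\gamma/2})$, and
$n=2^{K^{O(1)}}n_0^{O(t)}$. For constant $t$, the reduction takes polynomial time
and the gap is as large a constant as we like. For $t$ a small constant times
$\log\log n_0$, we have $n=n_0^{O(\log\log n_0)}$ and the gap is
$\log^{\Omega(1)}n$. \qed

\section{Final Remarks}

Theorem~\ref{thm:main} has two consequences that do not mention algorithms. By
(X.3), allowing edges outside $G$ reduces the size of the best
$(1+\epsilon)$-approximation by at most a polylogarithmic factor. Also, the cost
of accuracy is essentially at most quadratic for each individual graph: for
$\epsilon\le\alpha\le1$ and $\epsilon<1/2$,
\[
 \opt(G,\epsilon)\le\Ot(\alpha^2/\epsilon^2)\,\opt(G,\alpha).
\]

Two gaps remain. The powers of the logarithm in Theorems~\ref{thm:main}
and~\ref{thm:hard} are far apart. And our running time is not nearly linear when
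$m$ is much smaller than $n/\epsilon^2$. The extra term comes only from the
polynomial $p_t$ in step 3 of \alg{Reweight}. A nearly-linear time method for
projecting accurately onto the kernel of $B^T$ would remove it.

\end{document}
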